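\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}
\newcommand\R{{\mathbb R}}
\newcommand\E{{\mathbb E}}
\newcommand\PP{{\mathbb P}}
\newcommand\La{\Lambda}
\newcommand\ga{\gamma}
\newcommand\eps{\varepsilon}
\newcommand{\lin}[1]{\langle #1,\gamma\rangle}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\dist}{dist}
\allowdisplaybreaks

\begin{document}

\begin{center}{\Large\bf Optimal mixing of the Metropolis dynamics\\ of hard spheres through a comparison\\ with Glauber dynamics}\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\small
\begin{center}{\bf Abstract}\end{center}
\noindent The global Metropolis dynamics of $n$ hard spheres on a $d$-dimensional torus moves a random sphere to a random place, unless this creates an overlap. We prove that it mixes in $O(n\log n)$ steps, from every initial configuration, at all densities up to $c\,d\,2^{-d}$, where $c>0$ is an absolute constant. The known range was $2^{-d-1}$, and $d\,2^{-d}$ is the order at which slow mixing is predicted to begin. For hard disks we reach the density $0.254$. The known bound was $0.154$, due to Hayes and Moore, who expected that it could be raised above $1/4$. The proof treats a long jump as a death followed by a birth, and compares the system with a Glauber dynamics whose activity is fixed by the free volume.}
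\vspace{3mm}

\noindent{\it MSC:} 60K35, 60J05, 82B21, 52C17\vspace{1.5mm}

\noindent{\it Keywords:} Hard spheres; Metropolis algorithm; Kawasaki dynamics; Glauber dynamics; Mixing time

\section{Introduction}

The Metropolis algorithm was invented in order to sample a system of hard disks \cite{MRRTT}. We deal with its global-move version on the torus $\La=\R^d/L\mathbb Z^d$, $d\ge2$. A \emph{packing} is a finite set $\ga\subset\La$ whose points, the centres of unlabelled spheres of diameter 1, are at mutual distances at least 1. For a finite set $\eta$, let $A_\eta$ be its \emph{free set}, which consists of the points at distance at least 1 from $\eta$. On packings with $n$ points, the transition operator is
\begin{equation}\label{P}
(PF)(\ga)=F(\ga)+\frac1{n|\La|}\sum_{x\in\ga}\int_{A_{\ga\setminus x}}\big(F(\ga\setminus x\cup y)-F(\ga)\big)\,dy .
\end{equation}
It is reversible with respect to the uniform distribution $\mu$ on such packings. The density $\varphi$ is the fraction of $\La$ occupied by the spheres. The mixing time $t_{\rm mix}(\eps)$ is the number of steps needed to come within $\eps$ of $\mu$ in total variation from every initial packing. The problem is to find the densities at which it grows polynomially in $n$.

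Kannan, Mahoney and Montenegro \cite{KMM} proved $O(n\log n)$ mixing for $\varphi<2^{-d-1}$. For disks, Hayes and Moore \cite{HM} raised $1/8$ to $0.154$, and stated their belief that the bound can be pushed above $1/4$. To our knowledge, these are still the best results for \eqref{P}. A spectral gap at lower densities was obtained in \cite{BCPP}, and \cite{KVZ} gives a different algorithm which samples $\mu$ for $\varphi\le(1-\eps)2^{-d}$ and large $d$. Parisi and Zamponi \cite{PZ} predict that slow dynamics sets in at about $4.8\,d\,2^{-d}$.

More is known when the number of spheres is allowed to fluctuate. Kondratiev, Kuna and Ohlerich \cite{KKO} found a Fourier criterion for a spectral gap of the Glauber (birth-and-death) dynamics. Starting from it, G\"obel et al.\ \cite{G} recently proved optimal mixing of a grand canonical block dynamics, and analyticity of the canonical free energy, up to densities of order $d\,2^{-d}$.

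We connect the two settings by an idea of Finkelshtein, Kondratiev and Lytvynov \cite{FKL}. They showed, for potentials without hard core at low activity, that a Kawasaki dynamics with very long jumps becomes a Glauber dynamics. The two ends of a jump decouple, and the distant particles act only as a reservoir. The chain \eqref{P} is a Kawasaki dynamics with jumps of macroscopic length. Informally, it should therefore look like a Glauber dynamics with activity $n/|A_\ga|$, and should mix rapidly as long as this activity satisfies the criterion of \cite{KKO}. To make this a proof, we need a quantitative comparison which remains valid when any subset of the spheres is frozen in arbitrary positions.

Our main result (Theorems \ref{mixing} and \ref{densities}) is that $t_{\rm mix}(\eps)\le Cn\log(n/\eps)$ on all large tori, with $C=C(d,\varphi_0)$, for $\varphi\le\varphi_0$ in each of the following cases:
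\begin{itemize}
\item $d=2$ and $\varphi_0=0.254$;
\item $d\ge3$ and $\varphi_0$ is any number less than $2^{-d}$;
\item $d\ge2$ and $\varphi_0=c\,d\,2^{-d}$, where $c>0$ is an absolute constant.
\end{itemize}
The order $n\log n$ is optimal, since every sphere has to move at least once.

The proof has two main new ingredients. The first transfers variance bounds from the grand canonical to the canonical ensemble, using only an inequality of Ginibre \cite{Gin}. On graphs, such a transfer was carried out in \cite{JMPV} by means of zero-freeness and Edgeworth expansions. The second is geometric. Equal balls of density $t\le c_0d$ cannot cover space, by the theorem of Coxeter, Few and Rogers \cite{CFR}. We show that they leave uncovered a fraction at least $\frac12e^{-400t}$ of it.

Section \ref{s2} fixes the notation and our conditions on the density. In Section \ref{s3}, we estimate variances for Kawasaki dynamics with a reservoir and pass to the Glauber limit. The two ensembles are compared in Section \ref{s4}, and the mixing bound is proved in Section \ref{s5}. The conditions are verified in Section \ref{s6}. Section \ref{s7} contains remarks and open problems.

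\section{Gibbs measures of hard spheres}\label{s2}

We assume $L>4$, and normalize the Lebesgue measure $dx$ so that the open ball $B(x,1)$ has volume 1. We write $|A|$ for volume and $V=|\La|$, so that $n/V=2^d\varphi$. In particular, $|A_\eta|\ge V-\#\eta$. We also put $\lin g=\sum_{x\in\ga}g(x)$.

Let $f$ be the indicator of $B(0,1)$. Its Fourier transform is
\[
\hat f(k)=\Gamma(d/2+1)\,(2/|k|)^{d/2}J_{d/2}(|k|).
\]
Put $\kappa=\kappa_d=-\min\hat f$. By Parseval's identity,
\begin{equation}\label{Fourier}
\iint_{\La^2}f(x-y)g(x)g(y)\,dx\,dy\ge-\kappa\int_\La g^2\,dx .
\end{equation}
We have
\begin{equation}\label{kappa}
\kappa_d\le\kappa_2<2/15,\qquad \kappa_d\le2\sqrt d\,(2/e)^{d/2}.
\end{equation}
Indeed, $\kappa_2=-\min 2J_1(r)/r=0.13227\ldots$, see also \cite[Table 1]{G}. The projection to a plane of the uniform law on a ball is a mixture of uniform laws on centred disks, whence $\kappa_d\le\kappa_2$. The last bound follows from Stirling's formula, since $J_{d/2}>0$ on $(0,d/2]$ and $|J_{d/2}|\le1$.

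A \emph{weight} is a bounded Borel function $w:\La\to[0,\infty)$. Set
\[
Z_k(w)=\frac1{k!}\int_{\La^k}\prod_iw(x_i)\prod_{i<j}(1-f(x_i-x_j))\,dx_1\dotsm dx_k,\qquad \Xi(w)=\sum_{k\ge0}Z_k(w).
\]
The grand canonical measure $\PP_w$ on packings is the one with partition function $\Xi(w)$. We write $\E_w$ and $\Var_w$ for its mean and variance, and $N=\#\ga$. The Georgii--Nguyen--Zessin identity gives
\begin{equation}\label{GNZ}
\E_w\lin g=\E_w\int_{A_\ga}gw\,dx .
\end{equation}

The canonical measure is $\mu_{m,w}=\PP_w(\,\cdot\mid N=m)$. When convenient, we list its points in random order as $x_1,\dots,x_m$. Put
\[
W(w)=\inf_{\#\eta\le m-1}\int_{A_\eta}w\,dx .
\]
Given the other points, $x_i$ has a density proportional to $w$ on their free set, and so bounded by $w/W(w)$. If $W(w)\ge\|w\|_\infty>0$, the density $p_w$ of $x_1$ satisfies
\begin{equation}\label{marg}
\frac{w(x)}{\int w}\Big(1-\frac{\|w\|_\infty}{W(w)}\Big)^{m-1}\le p_w(x)\le\frac{w(x)}{W(w)} .
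\end{equation}
For the lower bound, note that each of $x_2,\dots,x_m$ lies in $B(x,1)$ with conditional probability at most $\|w\|_\infty/W(w)$, whatever the other points are.

We call $\theta>0$ \emph{admissible} if there are $\theta'>\theta$, $u>0$, $z\in(0,1/\kappa)$ and $\alpha\ge0$ for which the following conditions hold for all large $L$.

(F) (Free volume) $|A_\eta|\ge uV$ whenever $\#\eta\le\theta'V$.

(O) (Occupancy) $\E_{z1_A}N\ge\alpha|A|$ for each Borel set $A\subset\La$.

(D) (Density) $\theta-t<\max\{\alpha(1-t),zu\}$ for all $t\in[0,\theta]$.

\noindent As we shall see, these conditions guarantee that the effective activity stays below $z$, whichever spheres are frozen.

\section{Kawasaki dynamics with a reservoir and its Glauber limit}\label{s3}

Add to $\La$ a point $\infty$, at which particles do not interact. Thus, put $f(x,y)=f(x-y)$ on $\La^2$, and $f(x,y)=0$ if $x$ or $y$ is $\infty$. For a weight $w$ and a number $b\ge0$, let $\nu=w\,dx+b\,\delta_\infty$. Let $\pi_m$ be the probability measure proportional to $\prod_{i<j}(1-f(x_i,x_j))\,\nu^{\otimes m}$. Denote by $E_i$ the conditional expectation given all coordinates except $x_i$, and put $Q_i=1-E_i$. The operator $H=\sum_iQ_i$ generates a Kawasaki dynamics in which particles can jump to and from infinity.

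The next lemma reduces $m$ particles to two, as in the arguments of Knabe \cite{Kn} and Oppenheim \cite{Op}, see also \cite{BCPP,CL}. For independent sets in graphs, the least eigenvalue is used in the same way in \cite{AL,KOT}.

\begin{lemma}\label{gap}
Let $W:=W(w)+b>0$ and $\beta:=(m-1)\kappa\|w\|_\infty/W<1$. Then, for each symmetric $F\in L^2(\pi_m)$,
\[
(1-\beta)\Var_{\pi_m}F\le\sum_{i=1}^m\|Q_iF\|^2 .
\]
\end{lemma}

\begin{proof}
The case $m=1$ is trivial. For $m\ge2$, put $\chi=\kappa\|w\|_\infty/W<1$.

Let first $m=2$. The marginal of $\pi_2$ is proportional to $W_x\,\nu(dx)$, where $W_x=\int(1-f(x,y))\,\nu(dy)\ge W$. If $\int g\,d\nu=0$, then by \eqref{Fourier}
\[
\iint g(x)g(y)(1-f(x,y))\,\nu(dx)\nu(dy)\le\kappa\int_\La g^2w^2\,dx\le\chi\int g(x)^2W_x\,\nu(dx).
\]
So the quadratic form $q(g)=\pi_2(g(x_1)g(x_2))-\chi\,\pi_2(g(x_1)^2)$ is non-positive on a hyperplane, and cannot be positive definite on a two-dimensional space. It is positive on non-zero constants, which are $q$-orthogonal to the functions of mean zero. Hence
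\begin{equation}\label{two}
\pi_2(g(x_1)g(x_2))\le\chi\,\pi_2(g(x_1)^2)\quad\text{if }\pi_2(g(x_1))=0 .
\end{equation}
Let $F$ be symmetric with mean zero, and let $g(x_1)=E_2F$. Then
\[
2\|g\|^2=\langle F,g(x_1)+g(x_2)\rangle\le\|F\|\sqrt{2(1+\chi)}\,\|g\|,
\]
so that $\langle F,HF\rangle=2\|F\|^2-2\|g\|^2\ge(1-\chi)\|F\|^2$. Since $H$ preserves symmetric functions, the spectral theorem gives $H^2\ge(1-\chi)H$ on them. This means that
\begin{equation}\label{pair}
2\langle Q_1F,Q_2F\rangle\ge-\chi\big(\|Q_1F\|^2+\|Q_2F\|^2\big).
\end{equation}

For general $m$, fix all coordinates except $x_i$ and $x_j$. This restricts $w$ to a free set, and the bound $W_x\ge W$ still holds. Thus \eqref{pair} holds for $Q_i$ and $Q_j$. Summing over the pairs, we get $H^2\ge(1-\beta)H$ on symmetric functions.

It remains to show that $HF=0$ forces $F$ to be constant. By induction on $m$, applied with $x_1$ fixed, we have $F=g(x_1)$. By symmetry, $g(x_1)=g(x_2)$ a.s. As $W>0$, the law of $(x_1,x_2)$ has a density with respect to $\pi_2$ which is bounded above and away from zero. Now \eqref{two} shows that $g$ is constant.
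\end{proof}

\begin{theorem}\label{linear}
Let $w$ be a weight and $g$ a bounded function on $\La$.

{\rm i)} If $W(w)>0$ and $\beta=(m-1)\kappa\|w\|_\infty/W(w)<1$, then
\[
\Var_{\mu_{m,w}}\lin g\le(1-\beta)^{-1}\mu_{m,w}(\lin{g^2}).
\]

{\rm ii)} If $\kappa\|w\|_\infty<1$, then
\[
\Var_w\lin g\le(1-\kappa\|w\|_\infty)^{-1}\int g^2w\,dx .
\]
\end{theorem}

\begin{proof}
Set $g(\infty)=0$ and $F=\sum_ig(x_i)$, so that $\|Q_iF\|\le\|g(x_i)\|$. For i), apply Lemma \ref{gap} with $b=0$. For ii), take $b=m$, so that $\beta\le\kappa\|w\|_\infty$. The particles lying in $\La$ have a law whose density with respect to $\PP_w$ is proportional to $m!/((m-N)!\,m^N)$. Since $N$ is bounded, this density tends to 1 uniformly as $m\to\infty$. Pass to the limit and use \eqref{GNZ}.
\end{proof}

Part ii) is the spectral gap inequality of \cite{KKO} for linear functions. We have obtained it here from the Kawasaki-to-Glauber limit.

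\section{Comparison of the ensembles}\label{s4}

In this section and the next one, $\theta$ is admissible, $n\le\theta V$, and $V$ is sufficiently large. Positive constants $c$, $C$ and the lower bound on $V$ depend only on $d,\theta,\theta',u,z,\alpha$. We freeze an arbitrary packing $\tau$ with $\#\tau=n-m$, $1\le m\le n$, and write
\[
A=A_\tau,\qquad W=W(1_A)\ge uV,\qquad s=m/(uV).
\]
The conditional law of the other $m$ spheres is $\mu_{m,1_A}$. All weights below vanish outside $A$.

\begin{theorem}\label{transfer}
There are constants $\zeta\in(0,1/2]$ and $K_0\ge1$ such that, if $s\ge10^{-3}$ and $|w-1|\le\zeta$ on $A$, then for each bounded $g$
\[
\Var_{\mu_{m,w}}\lin g\le K_0\,\mu_{m,w}(\lin{g^2}).
\]
\end{theorem}

\begin{proof}
Fix $z_1\in(z,1/\kappa)$, and require that $z(1+\zeta)e^\zeta\le z_1$. Theorem \ref{linear} ii) applies uniformly to all weights bounded by $z_1$. In particular, $N$ has variance at most $CV$ for all of them.

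\emph{Step 1: the effective activity.} By (D), there is $\eps_0\in(0,\theta'-\theta)$ such that $\max\{\alpha(1-t),zu\}\ge\theta-t+\eps_0$ on $[0,\theta]$. We claim that
\begin{equation}\label{room}
\E_{z1_A}N\ge m+\eps_0V/2 .
\end{equation}
Suppose not. By Chebyshev's inequality, $\#\tau+N\le\theta'V$ with probability at least $1-C/V$. Then \eqref{GNZ} and (F) give $\E_{z1_A}N\ge zuV-C$. With $t=\#\tau/V$, condition (O) gives $\E_{z1_A}N\ge\alpha(1-t)V$. Since $m\le(\theta-t)V$, we obtain $\E_{z1_A}N\ge m+\eps_0V-C$, a contradiction.

For $r\in[0,1]$, the derivative in $r$ of $\E_{zw^r1_A}N$ is the covariance of $N$ and $\lin{\log w}$. Its modulus is at most $C\zeta V$, with $C$ independent of $\zeta$. We fix $\zeta$ so small that \eqref{room} implies $\E_{zw}N\ge m$. By continuity, there is $z'\in(0,z]$ such that the weight $a=z'w$ satisfies
\[
\E_aN=m .
\]
Note that $\mu_{m,a}=\mu_{m,w}$. Moreover, $10^{-3}uV\le m\le\int a$, which bounds $z'$ from below. It follows that each weight $b=ae^{g}$ with $|g|\le\zeta$ satisfies $c\le b\le z_1$ on $A$.

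\emph{Step 2: the probability that $N=m$.} Let $b$ be such a weight, $Z_k=Z_k(b)$, and $Y(\ga)=\int_{A_\ga}b\,dx$. Then $\rho_k:=(k+1)Z_{k+1}/Z_k$ equals $\mu_{k,b}(Y)$. Adding a point to $\ga$ decreases $Y$ by at most $z_1$. Therefore
\[
\rho_k\rho_{k+1}\ge\mu_{k,b}\big(Y(Y-z_1)\big)\ge\rho_k^2-z_1\rho_k ,
\]
which is Ginibre's inequality \cite{Gin}. Choose a constant $\delta>0$ so small that all $k$ in $I=[m-\delta V,m+\delta V]$ satisfy $k\ge\delta V$ and $\#\tau+k\le\theta'V$. For these $k$, (F) gives $\rho_k\ge cV$. Hence the second differences of $\log Z_k$ on $I$ are at least $-C/V$, and
\begin{equation}\label{semi}
Z_{k-j}Z_{k+j}\ge e^{-Cj^2/V}Z_k^2,\qquad k\pm j\in I .
\end{equation}
In particular, $Z_{k-j}+Z_{k+j}\ge cZ_k$ for $1\le j\le\sqrt V$. Summing over $j$, we get
\begin{equation}\label{upper}
Z_k(b)\le CV^{-1/2}\,\Xi(b),\qquad|k-m|\le\delta V/2 .
\end{equation}
Now let $b=a$. By Chebyshev's inequality, some $k$ with $|k-m|\le C\sqrt V$ satisfies $Z_k(a)\ge cV^{-1/2}\Xi(a)$. Apply \eqref{semi} with $j=k-m$, and bound $Z_{2k-m}(a)$ by \eqref{upper}. This yields
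\begin{equation}\label{lower}
Z_m(a)\ge cV^{-1/2}\,\Xi(a).
\end{equation}

\emph{Step 3: the variance.} Let $|g|\le\zeta$, $\int_Ag^2\le1$, and $M=\E_a\lin g$. By \eqref{upper} and \eqref{lower},
\[
\mu_{m,w}\big(e^{\pm\lin g}\big)=\frac{Z_m(ae^{\pm g})}{Z_m(a)}\le C\,\frac{\Xi(ae^{\pm g})}{\Xi(a)}\le Ce^{\pm M}.
\]
The last inequality is Taylor's formula for $r\mapsto\log\Xi(ae^{rg})$, whose second derivative on $[-1,1]$ is bounded by Theorem \ref{linear} ii). Thus $\cosh(\lin g-M)$ has bounded mean under $\mu_{m,w}$, and $\Var_{\mu_{m,w}}\lin g\le C$.

If we only know that $\int_Ag^2\le1$, we split off the part $g'=g1_{\{|g|>\zeta\}}$, for which $\int_A|g'|\le1/\zeta$. The conditional densities of the points are at most $C/V$, and $m\le\theta V$. So
\[
\mu_{m,w}\big(\lin{g'}^2\big)\le C\int_Ag^2+C\Big(\int_A|g'|\Big)^2\le C .
\]
By homogeneity, $\Var_{\mu_{m,w}}\lin g\le C\int_Ag^2$ for all bounded $g$. Finally, \eqref{marg} gives $mp_w\ge c$ on $A$, so that $\int_Ag^2\le C\mu_{m,w}(\lin{g^2})$.
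\end{proof}

\section{Convergence to equilibrium}\label{s5}

For a probability measure $\nu$ and $F\ge0$, let $\Ent_\nu F=\nu(F\log F)-\nu(F)\log\nu(F)$.

\begin{theorem}\label{mixing}
Let $\theta$ be admissible. There are $C$ and $L_0$ such that, for $L\ge L_0$ and $2\le n\le\theta V$, each bounded function $F\ge0$ on packings satisfies
\begin{equation}\label{contr}
\Ent_\mu(PF)\le\Big(1-\frac1{Cn}\Big)\Ent_\mu F .
\end{equation}
Moreover, $t_{\rm mix}(\eps)\le Cn\log(n/\eps)$ for all $\eps\in(0,1/2)$.
\end{theorem}

We pass from variances to entropy through an inequality of the type known as entropic independence \cite{AJKPV}. The truncation below follows the pattern of \cite{AJKPV,CFYZ}. We need, in addition, that the constant be close to 1 when few spheres are unfrozen.

Keep the notation of Section \ref{s4}. Let $p=p_{1_A}$, and for a weight $h$ put
\[
p(h)=\int hp\,dx,\qquad \Phi(h)=\mu_{m,1_A}\Big(\prod_{i=1}^mh(x_i)\Big).
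\]

\begin{lemma}\label{BL}
There is a constant $C_1$ such that, with $K=1+C_1\sqrt{m/V}$, we have $\Phi(h)\le p(h^K)^{m/K}$ for all weights $h$.
\end{lemma}

\begin{proof}
We begin with three general estimates. Since $|A|\le W+m\le(1+s)W$, formula \eqref{marg} gives
\begin{equation}\label{p}
p\le1/W\le e^{3s}p\quad\text{on }A .
\end{equation}
Integrating over one coordinate at a time, we obtain from \eqref{p}, for weights $h,h_1,w$ with $W(w)>0$,
\begin{equation}\label{crude}
\Phi(h)\le\big(e^{3s}p(h)\big)^m,\qquad\Phi(w+h_1)\le\Phi(w)\exp\Big[m\,\frac{e^{3s}W}{W(w)}\,p(h_1)\Big].
\end{equation}
Next, let $K\ge1$ and $w_t=(1-t+tw^K)^{1/K}1_A$. Suppose that
\begin{equation}\label{SI}
\Var_{\mu_{m,w_t}}\lin g\le K\mu_{m,w_t}(\lin{g^2})\quad\text{for all bounded $g$ and }t\in[0,1).
\end{equation}
With $g_t=(w^K-1)/(1-t+tw^K)$, we have
\[
\frac{d^2}{dt^2}\log\Phi(w_t)=K^{-2}\Var_{\mu_{m,w_t}}\lin{g_t}-K^{-1}\mu_{m,w_t}(\lin{g_t^2})\le0 .
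\]
Comparison with the tangent at $t=0$ shows that \eqref{SI} implies
\begin{equation}\label{tangent}
\log\Phi(w)\le\frac mK\,p(w^K-1).
\end{equation}

The inequality of the lemma becomes weaker as $K$ grows. So it suffices to prove it with $K=1+4\sqrt s$ if $s\le10^{-3}$, and with some constant $K$ otherwise. By homogeneity, we assume $p(h^K)=1$ and show that $\Phi(h)\le1$.

Case 1: $s\le10^{-3}$. By \eqref{crude}, we may assume that $p(h)\ge e^{-3s}\ge1-3s$. Put $w=\min\{h,e\}$ and $h_1=h-w$. The function $x^K-1-K(x-1)$ is non-negative, and its derivative is at least $K(K-1)$ for $x\ge e$. Evaluating it at $h$ and integrating against $p$, we get
\[
p(h_1)\le\frac{1-p(h)}{K-1}\le\frac34\sqrt s .
\]
Therefore, by \eqref{p},
\[
W(w)\ge\int w-em\ge W\big(p(w)-es\big)\ge W\big(1-6s-\tfrac34\sqrt s\big)\ge W(1-\sqrt s).
\]
On $A$ we have $1-t+tw\le w_t\le e$. Hence Theorem \ref{linear} i) applies to $w_t$ with $\beta\le3s$, and gives \eqref{SI}. Furthermore, $e^{3s}/(1-\sqrt s)\le e^{K-1}$ and $Ke^{K-1}h_1\le h^K-w^K$. By \eqref{crude} and \eqref{tangent},
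\[
\log\Phi(h)\le\frac mK\,p(w^K-1)+me^{K-1}p(h_1)\le\frac mK\,p(h^K-1)=0 .
\]

Case 2: $s>10^{-3}$. On $A$, let $w$ be $h$ truncated to the interval $[1-\zeta,1+\zeta]$, and let $h_1=(h-1-\zeta)_+$, so that $h\le w+h_1$. Theorem \ref{transfer} gives \eqref{SI} with $K_0$ in place of $K$. With $R=e^{3\theta/u}/(1-\zeta)$, we obtain
\[
\log\Phi(h)\le m\,p\Big(\frac{w^{K_0}-1}{K_0}+Rh_1\Big).
\]
Choose $K\ge K_0$ such that $(1+\zeta)^{K-1}\ge R$ and $1/K\le(1-(1-\zeta)^{K_0})/K_0$. Then the integrand is at most $(h^K-1)/K$. For $|h-1|\le\zeta$, this holds because $(h^K-1)/K$ increases with $K$. For larger and smaller $h$, it follows from the first and the second condition on $K$, respectively. So $\log\Phi(h)\le0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mixing}]
Let $F$ be a bounded symmetric probability density with respect to $\nu=\mu_{m,1_A}$, and let $g(x_1)=\nu(F\mid x_1)$. With $K=K_m$ from Lemma \ref{BL} and $h=g^{1/K}$, the variational formula for entropy gives
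\begin{equation}\label{EI}
\Ent_\nu F\ge\nu\Big(F\sum_i\log h(x_i)\Big)-\log\Phi(h)\ge\frac m{K_m}\Ent_pg .
\end{equation}
Write $\Ent_iF$ for the entropy in $x_i$, the other coordinates being fixed. Let $c_m$ be the largest number such that
\[
\sum_{i=1}^m\nu(\Ent_iF)\ge c_m\Ent_\nu F
\]
for all $\tau$ with $n-m$ points and all bounded symmetric $F\ge0$. Clearly, $c_1=1$. As in \cite{CCL}, we condition on one particle, which here amounts to adding it to $\tau$. By \eqref{EI} and symmetry,
\[
\Big(1-\frac{K_m}m\Big)\Ent_\nu F\le\Ent_\nu F-\Ent_pg\le\frac1{c_{m-1}}\,\frac{m-1}m\sum_{i=1}^m\nu(\Ent_iF).
\]
Thus $c_m\ge c_{m-1}\big(1-2C_1/\sqrt{mV}\big)$ for $m\ge2$. Since $\sum_{m\le n}(mV)^{-1/2}\le2\sqrt\theta$, we get $c_n\ge\exp(-8C_1\sqrt\theta)$ for large $V$.

Now take $\tau=\varnothing$. We have $P=\frac1n\sum_iP_i$ with $P_i=u_iE_i+(1-u_i)$, where $u_i=|A_{\ga\setminus x_i}|/V\ge u$ does not depend on $x_i$. By convexity, $\Ent_i(P_iF)\le(1-u)\Ent_iF$, while $E_iP_iF=E_iF$. Hence
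\[
\Ent_\mu(PF)\le\frac1n\sum_i\Ent_\mu(P_iF)\le\Ent_\mu F-\frac un\sum_i\mu(\Ent_iF),
\]
which proves \eqref{contr}.

Finally, start the chain from any packing, and label its spheres. At each step, a given sphere moves with conditional probability at least $u/n$. So all the spheres have moved by the time $t_0=\lceil(n/u)\log(2n/\eps)\rceil$, except with probability $\eps/2$. On this event, their positions coincide with the proposals made at some $n$ distinct times. The proposals are independent and uniform, and the labelled version of $\mu$ has density at least $V^{-n}$ on packings. Hence, conditionally on this event, the law at time $t_0$ has density at most $2t_0^n$ with respect to $\mu$. The same bound holds after the labels are forgotten. By \eqref{contr} and Pinsker's inequality, $t$ further steps bring this law within
\[
\big(\tfrac12e^{-t/(Cn)}\log(2t_0^n)\big)^{1/2}
\]
of $\mu$. This is at most $\eps/2$ for some $t=O(n\log(n/\eps))$.
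\end{proof}

\section{Admissible densities}\label{s6}

\begin{theorem}\label{densities}
The following values of $\theta=2^d\varphi_0$ are admissible:

{\rm i)} $\theta=1.016$, if $d=2$;

{\rm ii)} each $\theta<1$, if $d\ge3$;

{\rm iii)} $\theta=cd$, for all $d\ge2$, where $c>0$ is an absolute constant.
\end{theorem}

We need two lemmas. The first one uses the local occupancy method, which was applied to hard spheres in \cite{JJP}.

\begin{lemma}\label{occ}
Let $z=15/2$. Then {\rm (O)} holds with $\alpha=1.08$ if $d=2$, and with $\alpha=1$ if $d\ge3$.
\end{lemma}

\begin{proof}
Let $\ga$ have the law $\PP_{z1_A}$. For $x\in A$, let $T$ be the set of points of $A\cap B(x,1)$ at distance at least 1 from $\ga\setminus B(x,1)$. Given $\ga\setminus B(x,1)$, the rest of $\ga$ has the law $\PP_{z1_T}$. Write $Z_k=Z_k(z1_T)$ and $\Xi=\Xi(z1_T)$. By \eqref{GNZ}, and by counting the points of $\ga$ in the balls $B(x,1)$,
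\[
\E N=\int_A\E\,\frac z\Xi\,dx,\qquad\E N\ge\int_A\E\,\frac{\sum_kkZ_k}\Xi\,dx .
\]
Combine these relations with coefficients $\omega$ and $1-\omega$, where $2-2\omega\ge\alpha$. The terms with $k\ge3$ then have the right sign, and it suffices to prove that
\begin{equation}\label{LP}
\omega z-\alpha+(1-\omega-\alpha)Z_1+(2-2\omega-\alpha)Z_2\ge0 .
\end{equation}
Let $a=|T|$, so that $Z_1=za$. By the Riesz rearrangement inequality \cite[Theorem 3.7]{LL}, $Z_2\ge z^2D(a)/2$. Here $D(a)$ is the measure of the set of ordered pairs at distance at least 1 in a ball of volume $a$.

Let $d=2$. The derivative $D'(a)$ is twice the volume of the part of the disk at distance at least 1 from a boundary point. In polar coordinates about this point,
\[
D'(a)=\frac2\pi\int_0^{\pi/2}(4a\cos^2\vartheta-1)_+\,d\vartheta,\qquad
D(a)=\frac1{4\pi}\int_0^{\pi/2}\frac{(4a\cos^2\vartheta-1)_+^2}{\cos^2\vartheta}\,d\vartheta .
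\]
So $D$ is convex, $D'(1/2)=1/\pi$, and $D(1/2)=1/(2\pi)-1/8$. Therefore $D(a)\ge a/\pi-1/8$. With $\omega=0.3$, the left hand side of \eqref{LP} is at least
\[
1.17-2.85a+9D(a)\ge0.045+(9/\pi-2.85)a>0 .
\]

Let $d\ge3$. Counting the pairs with $|x|,|y|\ge2^{-1/2}$ and $x\cdot y\le0$, we get $D(a)\ge y_0^2/2$, where $y_0=(a-0.36)_+$. With $\omega=1/4$, the left hand side of \eqref{LP} is at least $0.2-1.875y_0+7y_0^2$, which is positive.
\end{proof}

The second lemma rests on the Khatri--\v Sid\'ak inequality \cite{Kh,Si}. It states that $\mathsf g(K\cap S)\ge\mathsf g(K)\mathsf g(S)$ for a centred Gaussian measure $\mathsf g$, a symmetric convex set $K$, and a symmetric slab $S$. Its use for finding a point which meets many constraints goes back to Gluskin \cite{Gl}. We apply it repeatedly, with Gaussian steps of decreasing size. The point is that, on average, a step increases the squared distances to all centres, while the slabs keep it from being directed towards any of them.

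\begin{lemma}\label{free}
There is an absolute constant $c_0>0$ such that, if $0<t\le c_0d$ and $\#\eta\le tV$, then $|A_\eta|\ge\frac12e^{-400t}V$.
\end{lemma}

\begin{proof}
For $t\le1/2$, the bound $|A_\eta|\ge V-\#\eta$ suffices. So we may assume that $d\ge1/(2c_0)$. Put $J=\lceil\log d\rceil$ and $r_j=e^{-j/d}$, and for $0\le j<J$ put
\[
\sigma_j=j+4,\quad\Gamma_j=200t\,2^{-j},\quad\eps_j=2\sqrt{(\Gamma_j+\log d)/d},\quad\rho_j^2=(1-\eps_j)\sigma_j^2/d .
\]
If $c_0$ is small enough, then
\begin{equation}\label{small}
\sum_j\Big(\eps_j\sigma_j^2+\frac{\sigma_j^4}d\Big)\le\frac12,\quad\sum_j\frac{2\sigma_j}{\sqrt d}\le1,\quad r_J^2-\rho_j^2\ge0.81,\quad c_0+\frac{2J}d\le\frac14 .
\end{equation}
In particular, $\eps_j\le1/32$.

Let $G$ be a standard normal variable, independent of everything else. For fixed $j$ and $r\in[r_J,2]$, write $\bar r=(r^2-\rho_j^2)^{1/2}$, and define the random radius
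\[
R_j(r)=\bar r\exp\big(\sigma_jG_+/(d\bar r)\big).
\]
We have $\bar r^d\le r^d\exp(-(1-\eps_j)\sigma_j^2/(2r^2))$ and $\bar r^{-2}-r^{-2}\le2\sigma_j^2/d$. Hence
\begin{equation}\label{moment}
\E R_j(r)^d\le\bar r^d\big(1+e^{\sigma_j^2/(2\bar r^2)}\big)\le\lambda_jr^d,\qquad\lambda_j:=e^{\eps_j\sigma_j^2+\sigma_j^4/d}+e^{-\sigma_j^2/9}.
\end{equation}
By \eqref{small}, $\prod_j\lambda_j\le e<3$.

Extend $\eta$ periodically to $\R^d$. Let $Y_J$ be uniform in $[0,L)^d$, and let $S$ be the set of points of $\eta$ within distance 2 of $Y_J$. We construct a killed walk $Y_J,Y_{J-1},\dots,Y_0$ with two properties. First, $\dist(Y_j,S)\ge r_j$ on the event $\mathcal A_j$ that the walk is alive at $Y_j$. Second, for all $r>0$,
\begin{equation}\label{profile}
N_j(r):=\E\big[1_{\mathcal A_j}\,\#\{x\in S:|x-Y_j|\le r\}\big]\le t_jr^d,\qquad t_j:=t\lambda_j\dotsm\lambda_{J-1}\le3t .
\end{equation}
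At the start, we kill the walk if $\dist(Y_J,S)<r_J$. This has probability at most $te^{-J}\le c_0$, and \eqref{profile} holds with $t_J=t$.

Suppose that the walk is alive at $Y_{j+1}$. For $x\in S$ and a step $y\in\R^d$, put $\ell_x=|x-Y_{j+1}|$ and $\xi_x=y\cdot(x-Y_{j+1})/\ell_x$. If $|y|\ge\rho_j$ and $|Y_{j+1}+y-x|\le r$, then $\ell_x^2-2\ell_x\xi_x\le\bar r^2$, and so
\begin{equation}\label{geom}
\ell_x\le\xi_x+\sqrt{\xi_x^2+\bar r^2}\le\bar r\exp\big((\xi_x)_+/\bar r\big).
\end{equation}
Define
\[
a_x=\bar r_j\log(\ell_x/\bar r_j),\qquad K=\{y:|\xi_x|<a_x\text{ for all }x\in S\}.
\]
Since $\ell_x\ge r_je^{-1/d}$ and $0.9\le\bar r_j\le r_je^{-\rho_j^2/2}$, we have
\[
a_x\ge0.9\big((1-\eps_j)\sigma_j^2/2-1\big)/d\ge\sigma_j/d .
\]
Let $\mathsf g$ be the centred Gaussian measure with variance $(\sigma_j/d)^2$ in each coordinate. Put $q_x=\PP(G\ge da_x/\sigma_j)\le1/4$, with $a_x$ regarded as fixed, and $D=\sum_{x\in S}q_x$. By the Khatri--\v Sid\'ak inequality,
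\[
\mathsf g(K)\ge\prod_{x\in S}(1-2q_x)\ge e^{-4D}.
\]
The event $G\ge da_x/\sigma_j$ implies $\ell_x\le R_j(r_j)$. Thus, by \eqref{profile} and \eqref{moment},
\[
\E[1_{\mathcal A_{j+1}}D]\le\E N_{j+1}(R_j(r_j))\le3te^{-j}.
\]
We kill the walk if $4D>\Gamma_j$. By Markov's inequality, this has probability at most $0.06\,(2/e)^j$.

Otherwise, we draw $y$ from $\mathsf g(\,\cdot\mid K)$, a law bounded by $e^{\Gamma_j}\mathsf g$. We kill the walk unless $\rho_j\le|y|\le2\sigma_j/\sqrt d$. By the standard tail bounds for the $\chi^2$ distribution, this has probability at most
\[
e^{\Gamma_j}\big(e^{-d\eps_j^2/4}+e^{-d/2}\big)\le2/d .
\]
If the walk survives, we set $Y_j=Y_{j+1}+y$. By \eqref{geom} and the definition of $K$, $\dist(Y_j,S)\ge r_j$.

Let us check \eqref{profile}. Under $\mathsf g(\,\cdot\mid K)$ the variable $\xi_x$ is symmetric. By the Khatri--\v Sid\'ak inequality, $(\xi_x)_+$ is therefore stochastically dominated by $\sigma_jG_+/d$. For $r\in[r_j,2]$, formulas \eqref{geom} and \eqref{moment} now give
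\[
N_j(r)\le\E N_{j+1}(R_j(r))\le t_jr^d .
\]
For $r<r_j$ we have $N_j(r)=0$, and for $r>2$ we have $N_j(r)\le\E\,\#S\le t2^d$. This completes the construction.

The total probability of killing is at most $c_0+2J/d+0.06/(1-2/e)\le1/2$. A surviving walk has travelled a distance at most 1, by \eqref{small}. So $Y_0$ is at distance at least $r_0=1$ from the whole of $\eta$. On the other hand, the law of each step is bounded by $e^{\Gamma_j}$ times a fixed Gaussian law, and convolution preserves the uniform law on $\La$. Therefore
\[
\frac12\le\PP(\mathcal A_0)\le e^{\sum_j\Gamma_j}\,\frac{|A_\eta|}V\le e^{400t}\,\frac{|A_\eta|}V .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{densities}]
i) Take $z=15/2$ and $\alpha=1.08$, as allowed by \eqref{kappa} and Lemma \ref{occ}, and take $\theta'=1.02$. For (F), we use the following theorem of L.~Fejes T\'oth \cite[Chapter III, \S8]{FT}. If $k$ unit disks are placed in the plane, then the part of a convex polygon $\Pi$ with at most six sides which they cover has area at most $k|B\cap\Pi_0|$. Here $\Pi_0$ is a regular hexagon of area $|\Pi|/k$, concentric with the unit disk $B$.

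Apply this to large squares and the periodic extension of $\eta$. At density $\theta'$, the inradius of $\Pi_0$ is $\cos\vartheta$, where $\cos^2\vartheta=\pi/(2\sqrt3\,\theta')$, that is, $\vartheta=0.3394\ldots$ The uncovered fraction is therefore at least
\[
1-\theta'\Big(1-\frac6\pi(\vartheta-\sin\vartheta\cos\vartheta)\Big)=0.0296\ldots
\]
So (F) holds with $u=0.029$. Condition (D) holds as well: $1.016-t<1.08(1-t)$ for $t<0.8$, and $1.016-t\le0.216<zu$ for $t\ge0.8$.

ii) Take $z=15/2$, $\alpha=1$, $\theta'\in(\theta,1)$ and $u=1-\theta'$.

iii) Take $\theta'=2cd$ with $2c\le c_0$, $u=\frac12e^{-800cd}$, $z=1/(2\kappa)$ and $\alpha=0$. Then (O) is trivial, and (F) is Lemma \ref{free}. By \eqref{kappa}, (D) holds provided that
\[
8c\,d^{3/2}e^{800cd}(2/e)^{d/2}<1 .
\]
This is true for all $d$ if $c$ is small enough.
\end{proof}

\section{Concluding remarks and open problems}\label{s7}

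The constant $c$ given by our proof is very small, and the loss comes from Lemma \ref{free}. The proof of Theorem \ref{densities} iii) works as long as every arrangement of unit balls of density $\theta'$ leaves uncovered a fraction larger than $\theta\kappa_d$. It would therefore be useful to know the exact exponential rate of the least uncovered fraction when the density is proportional to $d$.

We have not proved slow mixing at any density. The optimality of the order $d\,2^{-d}$ thus remains a prediction of \cite{PZ}.

In the plane, the value $0.254$ is still far below the melting density, which is near $0.7$. Our method requires (F), and so cannot work beyond the covering density of the plane, which corresponds to $\varphi=\pi/(6\sqrt3)\approx0.302$. To go further, one would have to show that the dynamics escapes from the rare configurations which have almost no free volume.

\end{document}
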